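# The Marstrand–Mattila visibility problem for quantitatively unrectifiable sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** A problem going back to Marstrand (1954) asks whether almost every line through almost every point of a purely unrectifiable planar set of finite length meets the set only at that point. The answer was known for planar self-similar sets. We give a positive answer, in every dimension and codimension, for all sets of positive lower density whose non-flat scales are not extremely sparse. This includes every Ahlfors regular set without flat tangent measures. For these sets, the continuous-inverse theorem of Barański, Gutman and Śpiewak then holds at the critical dimension.

## 1. Introduction

Fix integers $1\le m<d$. An *$m$-set* is a Borel set $E\subset\mathbb R^d$ with $\mathcal H^m(E)<\infty$. It is *invisible from $y$* if almost every $(d-m)$-plane through $y$ misses $E\setminus\{y\}$.

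**Problem** (Marstrand [Mar]; Mattila [M04, Problem 12], [M23, Conjecture 4.15]). *Is every purely $m$-unrectifiable $m$-set invisible from $\mathcal H^m$-almost all of its own points?*

Barański, Gutman and Śpiewak [BGS] proved the following for a finite measure on a compact set $X$ with $\mathcal H^m(X)=0$. Almost every projection onto an $m$-plane is injective, with continuous inverse, on a set of full measure. They point to the Problem as the open question at the border of this theory.

The best previous results are these.

- In the plane, the points from which $E$ is visible form a set of dimension at most one, and dimension one can occur [Mar]. This set is purely unrectifiable and has zero $1$-capacity [M81]. None of this prevents it from containing $E$.
- Simon and Solomyak [SS] proved that planar self-similar $1$-sets with the open set condition, not lying on a line, are invisible from every point.
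- Tasso [T] proved in general that almost every projection is injective on a full-measure subset of $E$. The discarded null set depends on the projection, so this does not answer the Problem. He records [SS] as the only case in which the answer is known.

### Results

An $m$-set $E$ has *positive lower density* if $\liminf_{r\to0}r^{-m}\mathcal H^m(E\cap B(x,r))>0$ for almost every $x\in E$. Ahlfors regular sets have this property. We measure flatness by Tolsa-type coefficients
$$
\alpha_\nu(y,r)=\inf_{c\ge0,\,V}\ \sup_f\Big|r^{-m}\!\int f\Big(\frac{z-y}{r}\Big)d\nu(z)-c\int_Vf\,d\mathcal H^m\Big|.
$$
Here $V$ ranges over linear $m$-planes, and $f$ over $1$-Lipschitz functions supported in $B(0,1)$. We write $\alpha_E$ when $\nu=\mathcal H^m|_E$.

By the Marstrand–Mattila rectifiability criterion [M95, Ch. 16], an $m$-set of positive lower density is purely unrectifiable exactly when, at almost every point $y$, there is $b>0$ with $\alpha_E(y,2^{-j})\ge b$ for infinitely many $j$. We ask for a mild rate. Say that $E$ satisfies **(H)** at $y$ if, for some $b>0$ and every $a>1$,
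$$
\frac{\#\{j\in[n,an]:\ \alpha_E(y,2^{-j})\ge b\}}{\log n}\longrightarrow\infty\qquad(n\to\infty).\tag{H}
$$

**Theorem A.** *Let $E,F\subset\mathbb R^d$ be $m$-sets of positive lower density, with $E$ purely $m$-unrectifiable. Then $E$ is invisible from $\mathcal H^m$-almost every point of $F$ at which $F$ satisfies (H).*

**Corollary B.** *Let $E$ be an $m$-set of positive lower density satisfying (H) almost everywhere. Then $E$ is invisible from almost all of its own points. If $E$ is compact, then for almost every $m$-plane $V$ the set*
$$E_V=\{x\in E:\ E\cap(x+V^\perp)=\{x\}\}$$
*has full measure in $E$, and the orthogonal projection onto $V$ maps $E_V$ homeomorphically onto its image.*

Condition (H) holds at almost every point where there is no flat tangent measure. So Corollary B covers all uniformly disconnected Ahlfors $m$-regular sets, for example every bi-Lipschitz image of the four-corner Cantor set.

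Condition (H) also allows $E$ to be flat at almost all scales. It holds whenever the non-flat scales $2^{-j_1},2^{-j_2},\dots$ satisfy $j_{i+1}-j_i=o(j_i/\log j_i)$, for example when $j_i=i^{100}$.

I do not solve the Problem in full. Sets of zero lower density, and sets whose non-flat scales are too sparse for (H), remain open.

One ingredient of the proof is the following additive energy bound.

**Theorem C.** *Let $\nu$ be a compactly supported measure on $\mathbb R^d$ with $\nu(B(z,r))\le Mr^m$ for all $z,r$. Let $0<\delta<\rho$, and let $Y$ be a Borel set of diameter at most $\sqrt d\,\rho$. Suppose that each $y\in Y$ has at least $N$ dyadic scales $r\in[2\delta,\rho]$ with $\alpha_\nu(y,r)\ge b$. Then*
$$
\int_{|\xi|\le1/\delta}\big|\widehat{\nu|_Y}(\xi)\big|^4\,d\xi\le Ce^{-cN}\rho^{3m}\delta^{m-d},
$$
*where $C,c>0$ depend only on $d,M,b$.*

Power savings of this kind under hypotheses imposed at all or many scales are due to Dyatlov–Zahl, Cladek–Tao, Shmerkin and Khalil [DZ, CT, Sh, Kh]. Theorem C loses nothing at the flat scales, however many there are, and the non-flat scales may vary from point to point.

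Theorem C shows that small pieces of $F$ have Fourier decay in almost every direction (§3). Unrectifiability of $E$ supplies many approximately collinear triples in $E\times E\times F$. The Fourier decay lets us make them exactly collinear, along lines that were chosen to exclude this (§4). The comparison of incidence counts at successive accuracies follows the high–low method of [GSW, CPZ].

### Standard facts

We use the density theorems for $\mathcal H^m$ and the following facts from [M95, Chs. 3, 7, 15, 18].

1. For a uniformly random $k$-plane $V$, we have $\mathbb P(|P_Vz|\le t)\le C(t/|z|)^k$. By covering, if $\mathcal H^k(N)=0$, then for every $y$ almost every $(d-k)$-plane through $y$ misses $N\setminus\{y\}$.
2. Almost every fibre of a Lipschitz map from an $m$-set to $\mathbb R^m$ is finite.
3. Let $S\subset\mathbb R^{m+1}$ be a purely unrectifiable $m$-set. For almost every $x\in S$, every open double cone with vertex $x$ contains points of $S$ arbitrarily close to $x$.
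4. (Besicovitch–Federer.) An $m$-set is purely unrectifiable if and only if its projection onto almost every $m$-plane is null.

Balls are closed, and $\widehat\nu(\xi)=\int e^{-i\xi\cdot z}d\nu(z)$.

## 2. Proof of Theorem C

Let $Z$ be a standard Gaussian vector in $\mathbb R^d$. For a nonzero measure $\lambda$, let $\lambda_t$ be its convolution with the density of $tZ$, and put $s^\lambda_t=t\nabla\log\lambda_t$. Define
$$
\mathfrak e(y,t)=\min_\Pi\ \mathbb E\,|s_t^\nu(y+tZ)+\Pi Z|^2,
$$
where $\Pi$ ranges over all orthogonal projections of $\mathbb R^d$.

**Lemma 1.** *If $\alpha_\nu(y,r)\ge b$, then $\mathfrak e(y,t)\ge c(d,M,b)>0$ for $r/2\le t\le r$.*

*Proof.* Rescale so that $y=0$ and $r=1$, and suppose the lemma fails. Along a sequence of counterexamples, the measures converge vaguely to some $\tau$, and the values of $t$ and the minimizing projections converge too. The limit has the same growth bound and satisfies $\alpha_\tau(0,1)\ge b$. In particular $\tau\neq0$.

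By the growth bound, the Gaussian convolutions and their gradients converge locally uniformly. Fatou's lemma then gives $s_t^\tau(tw)=-\Pi w$ for all $w$. Hence $\tau_t(z)$ is a multiple of $e^{-|\Pi z|^2/2t^2}$.

Gaussian convolution is injective on tempered distributions, so $\tau$ is a multiple of Lebesgue measure on $\ker\Pi$. The growth bound at small and large radii forces $\dim\ker\Pi=m$. Thus $\alpha_\tau(0,1)=0$, a contradiction. ∎

By scaling assume $\rho=1$. Write $\nu_Y=\nu|_Y$ and
$$\mathcal E=\delta^{d-m}\int_{|\xi|\le1/\delta}|\widehat{\nu_Y}|^4,$$
and assume $\mathcal E>0$. By Lemma 1, $\int_\delta^1\mathfrak e(y,t)\,dt/t\ge cN$ on $Y$. It therefore suffices to find $\kappa\approx\mathcal E$, with $\kappa\le1/2$, and one point $y\in Y$ such that
$$
\int_\delta^1\mathfrak e(y,t)\frac{dt}t\le C\log(1/\kappa).\tag{1}
$$

Let $\mathbf S^\lambda(z)$ denote the function $(t,w)\mapsto s_t^\lambda(z+tw)$. We use the norm $\|\mathbf S\|^2=\int_\delta^1\mathbb E|\mathbf S(t,Z)|^2\,dt/t$.

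**Lemma 2.** *Let $K\ge2$, and let $\lambda$ be a probability measure whose support has diameter at most $\sqrt d+2$. Suppose that either*

*(i) $\lambda\le K\nu$; or*

*(ii) $\lambda(B(z,\delta))\le K\delta^m$ for all $z$, and $\nu(B(z,\delta))\ge\delta^m/K$ for $\lambda$-almost all $z$.*

*Then $\int\|\mathbf S^\lambda-\mathbf S^\nu\|^2d\lambda\le C\log K$.*

*Proof.* Put $\Phi(t)=\int\lambda_t\log(\lambda_t/\nu_t)$. Both $\lambda_t$ and $\nu_t$ solve $\partial_tu=t\Delta u$. Integration by parts gives de Bruijn's identity
$$-t\Phi'(t)=\int|s_t^\lambda-s_t^\nu|^2\lambda_t.$$
This is legitimate because both measures have compact support, so the logarithmic derivatives grow at most polynomially. The quantity to be bounded thus equals $\Phi(\delta)-\Phi(1)$.

Let $X\sim\lambda$ be independent of $Z$. Since $\nu_1\le C$ and $\lambda_1(X+Z)\ge ce^{-(|Z|+C)^2/2}$, we have $\Phi(1)\ge-C$.

In case (i), $\Phi(\delta)\le\log K$. In case (ii),
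$$\lambda_\delta\le CK\delta^{m-d},\qquad \nu_\delta(X+\delta Z)\ge cK^{-1}\delta^{m-d}e^{-(|Z|+1)^2/2},$$
so $\Phi(\delta)\le2\log K+C$. ∎

**Step 1: a measure that looks the same from all its points.** Let
$$f(v)=\delta^{-m}\int\nu_Y(B(y+v,\delta))\,d\nu_Y(y).$$
Then $f\le C$ and $\int f\le C\delta^{d-m}$, while Plancherel's theorem gives $\int f^2\ge c\,\mathcal E\delta^{d-m}$. Hence $\mathcal E\le C$. Also, for a small constant $c_1$, the set $\mathcal V=\{f\ge c_1\mathcal E\}$ has volume at least $c\,\mathcal E\delta^{d-m}$.

Put $\kappa=c_2\mathcal E$ and $\Omega=\{z:\nu_Y(B(z,\delta))\ge\kappa\delta^m\}$. We have $f(v)\le C\kappa+M\nu_Y(\Omega-v)$. So if $c_2$ is small, then $\kappa\le1/2$ and
$$
|\mathcal V|\ge\kappa\delta^{d-m},\qquad \nu_Y(\Omega-v)\ge\kappa\quad(v\in\mathcal V).
$$
Write $\ell=\log(1/\kappa)$. The set $\{(y,v):v\in\mathcal V,\ y+v\in\Omega\}$ has $\nu_Y\times\mathrm{Leb}$ measure at least $\kappa^2\delta^{d-m}$. Let $(X_0,V)$ be distributed according to the normalized restriction of $\nu_Y\times\mathrm{Leb}$ to this set.

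Given $V=v$, the law $\lambda$ of $X_0$ satisfies (i), and its translate $\lambda'$ by $v$ satisfies (ii), both with $K=C/\kappa$. Since $\mathbf S^{\lambda'}(y+v)=\mathbf S^\lambda(y)$, Lemma 2 gives
$$\mathbb E\|\mathbf S^\nu(X_0)-\mathbf S^\nu(X_0+V)\|^2\le C\ell.$$

Given $X_0=y$, the point $X_0+V$ is uniform on $\Omega_y=\Omega\cap(y+\mathcal V)$. With probability at least $1/2$ we have $|\Omega_{X_0}|\ge c\kappa^2\delta^{d-m}$. Hence there is $y\in Y$ for which this volume bound holds and the uniform law $\lambda$ on $\Omega_y$ satisfies
$$\int\|\mathbf S^\nu(y)-\mathbf S^\nu(z)\|^2d\lambda(z)\le C\ell.$$
This $\lambda$ satisfies (ii) with $K=C\kappa^{-2}$. Let $X\sim\lambda$ be independent of $Z$, and put $\Sigma_t=s_t^\lambda(X+tZ)$. Another application of Lemma 2 gives
$$
\int_\delta^1\mathbb E\,|\Sigma_t-s_t^\nu(y+tZ)|^2\frac{dt}t\le C\ell.\tag{2}
$$

**Step 2: such a measure is flat at most scales.** We use a Hermite expansion, as in Brown's proof of the central limit theorem [Br]. Differentiating the Gaussian gives $\Sigma_t=-\mathbb E[Z\mid X+tZ]$. Therefore $\mathbb E\Sigma_t=0$, and the matrix
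$$Q_t=\mathbb E[\Sigma_t\Sigma_t^{\mathsf T}]=-\mathbb E[\Sigma_tZ^{\mathsf T}]$$
satisfies $0\le Q_t\le I$. Decompose orthogonally
$$
\Sigma_t=-Q_tZ+R_t(Z)+e_t(X,Z),
$$
where $R_t$ contains only Hermite polynomials of degree at least two, and $\mathbb E\,e_t(X,w)=0$ for each $w$. Put $h(t)=\mathbb E|R_t|^2$ and $v(t)=\mathbb E|e_t|^2$. Then
$$
J(t):=\operatorname{tr}Q_t=\operatorname{tr}Q_t^2+h(t)+v(t)\le d.\tag{3}
$$
Since $s_t^\nu(y+tZ)$ is a function of $Z$ alone, (2) implies $\int_\delta^1v\,dt/t\le C\ell$.

Let $Z'=(Z+\sqrt3Z'')/2$, where $Z''$ is an independent standard Gaussian. By the semigroup property,
$$s_{2t}^\lambda(X+2tZ')=2\,\mathbb E[\Sigma_t\mid X+2tZ'].$$
Hence $J(2t)=2\,\mathbb E[s_{2t}^\lambda(X+2tZ')\cdot\Sigma_t]$. By Mehler's formula, conditioning on $Z'$ multiplies Hermite polynomials of degree $k$ in $Z$ by $2^{-k}$. Thus
$$
\begin{aligned}
J(2t)&\le\operatorname{tr}(Q_{2t}Q_t)+\tfrac12\sqrt{h(2t)h(t)}+2\sqrt{v(2t)v(t)}\\
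&\le\tfrac12\big(J(2t)+J(t)\big)-\tfrac14h(t)+\tfrac12\big(v(2t)+v(t)\big).
\end{aligned}
$$
So $h(t)\le2(J(t)-J(2t))+2v(t)+2v(2t)$. Integrating and using $0\le v\le J\le d$, we get $\int_\delta^1h\,dt/t\le C\ell$.

Let $q_i$ be the eigenvalues of $Q_t$, and let $\Pi_t$ be its spectral projection for $[1/2,1]$. By (3),
$$
\mathbb E|\Sigma_t+\Pi_tZ|^2=\sum_i\min(q_i,1-q_i)\le2\operatorname{tr}(Q_t-Q_t^2)=2h(t)+2v(t).
$$
Together with (2), this proves (1), and hence Theorem C. ∎

## 3. Local Fourier decay

Call $a$ *admissible* if it is rational and $1<a\le1+\frac1{10d}$. For such $a$ put
$$n_l=\lfloor a^l\rfloor,\qquad\rho_l=2^{-n_l}.$$
For large $l$,
$$
\frac{\rho_l^2}{\rho_{l+2}}\le\frac{\rho_l^{m+2}}{\rho_{l+2}^{m+1}}\le\rho_l^{1/2}.\tag{4}
$$
Let $W_l(y)$ be the half-open dyadic cube of side $\rho_l$ containing $y$. For a linear $(d-m)$-plane $L$, call the pair $(y,L)$ *$l$-good* for $\nu$ if
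$$
\big|\widehat{\nu|_{W_l(y)}}(\xi)\big|\le l^{-2}\nu(W_l(y))\quad\text{whenever }\ \xi\perp L\ \text{ and }\ \frac{l^{-3}}{\rho_{l+1}}\le|\xi|\le\frac{l^3}{\rho_{l+2}}.
$$

**Lemma 3.** *Let $F$ be an $m$-set of positive lower density. Up to a null set, the points of $F$ satisfying (H) form a countable union of compact sets $F_1$ for which $\nu=\mathcal H^m|_{F_1}$ has the following properties:*

- *$\nu(B(z,r))\le Cr^m$ for all $z,r$;*
- *for every admissible $a$, $\nu$-almost every $y$ and almost every $L$, the pair $(y,L)$ is $l$-good for all large $l$.*

*Proof.* First decompose into compact sets $F_0$ on which $b$ is fixed and $\mathcal H^m(F\cap B(y,r))\approx r^m$ uniformly for $y\in F_0$ and $r\le1$. The measure $\nu_0=\mathcal H^m|_{F_0}$ satisfies the growth bound.

At almost every $y\in F_0$ we have $\mathcal H^m(B(y,r)\cap F\setminus F_0)=o(r^m)$. So (H) holds there for $\nu_0$, with $b/2$ in place of $b$. By Egorov's theorem, decompose further into compact sets $F_1$ on which the limit in (H) is uniform for each ratio $1+1/i$. It is then uniform for each ratio greater than $1$.

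Fix $y\in F_1$ and a large $l$. Write $\rho=\rho_l$ and $\nu_W=\nu|_{W_l(y)}$. Let $R$ be a power of two such that $[R,2R]$ meets the frequency range above. There are $O(a^l)$ such $R$, and each satisfies $2R\ge2^{\sqrt a\,n_l}$. Theorem C, applied to $\nu_0$ and $Y=F_1\cap W_l(y)$, gives
$$
\int_{|\xi|\le4R}|\widehat{\nu_W}|^4\le Ce^{-cN_l}\rho^{3m}R^{d-m},\qquad\text{where }N_l/l\to\infty.
$$

The function $|\widehat{\nu_W}|$ is $C\rho^{m+1}$-Lipschitz. Put $h=cl^{-4}/\rho$. The set $\{R\le|\xi|\le2R:\ |\widehat{\nu_W}(\xi)|\ge l^{-4}\rho^m\}$ is therefore covered by at most
$$Cl^{16}e^{-cN_l}\rho^{-m}R^{d-m}h^{-d}$$
balls of radius $2h$ centred in it. By Fact 1, $L^\perp$ meets a given one of these balls with probability $O((h/R)^{d-m})$.

So the probability that $L^\perp$ meets the set for some $R$ is $O(a^ll^{16+4m}e^{-cN_l})$, which is summable in $l$. By Borel–Cantelli, for almost every $L$ and all large $l$, we have $|\widehat{\nu_W}|\le l^{-4}\rho_l^m$ on the required frequencies.

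Finally, only $O(\rho_l^{-m})$ dyadic cubes of side $\rho_l$ meet $F_0$. Hence $\nu\{y:\nu(W_l(y))<l^{-2}\rho_l^m\}=O(l^{-2})$. A second application of Borel–Cantelli finishes the proof. ∎

## 4. From Fourier decay to invisibility

**Proposition 4.** *Let $S\subset\mathbb R^{m+1}$ be a purely unrectifiable $m$-set of positive lower density. Let $P:\mathbb R^d\to\mathbb R^{m+1}$ be linear with $PP^*=I$, and write $\bar y=Py$. Let $\nu$ be a finite, compactly supported measure on $\mathbb R^d$ such that:*

*(a) $\displaystyle\sum_nn^{-3}\iint\min(2^{nm},|\bar y-\bar z|^{-m})\,d\nu(y)\,d\nu(z)<\infty$;*

*(b) for every admissible $a$, $\nu$-almost every $y$ and almost every line $\theta$ through $0$ in $\mathbb R^{m+1}$, the pair $(y,P^{-1}\theta)$ is $l$-good for all large $l$.*

*Then $S$ is invisible from $\bar y$ for $\nu$-almost every $y$.*

*Proof.* Suppose not. Write points of $\mathbb R^{m+1}$ as $p=(p',p_*)\in\mathbb R^m\times\mathbb R$. Let $\pi(p,q)=(q'-p')/(q_*-p_*)$ be the slope of the line $pq$.

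### Step 1: a uniform family of lines

Null sets are invisible from every point. By countable decomposition we can therefore find compact sets $S_0\subset S$ and $F_0\subset\mathbb R^d$, with $\nu(F_0)>0$, such that $S_0$ is visible from $\bar y$ for all $y\in F_0$.

Take these sets small, and apply a similarity of $\mathbb R^{m+1}$, which we absorb into the map $y\mapsto\bar y$. We may then assume
$$S_0\subset B(0,10^{-3}),\qquad \bar y\in B((0,1),10^{-3})\quad(y\in F_0).$$
Put $\mu=\mathcal H^m|_{S\cap B(0,10^{-2})}$. We may also assume that, for some $M$,
$$
\mu(B(p,t))\ge t^m/M\qquad(p\in S_0,\ 0<t\le1).\tag{5}
$$

Let $T(p,y,t)$ be the open $t$-neighbourhood of the line $p\bar y$. For $\nu$-almost every $y\in F_0$, almost every line through $\bar y$ has three properties:

- it meets $S_0$ in a finite set, by Fact 2;
- its $t$-neighbourhoods have $\mu$-measure $O(t^m)$, by the maximal theorem for the image of $\mu$ under $\pi(\cdot,\bar y)$;
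- its direction satisfies (b) for every admissible $a$.

The points of $S_0$ on such lines have positive $\mu$-measure, because their Lipschitz image under $\pi(\cdot,\bar y)$ has positive measure. These conditions are Borel in $(p,y)$. After enlarging $M$, we obtain $r_0>0$ and a set of pairs $(p,y)\in S_0\times F_0$ of positive $\mu\times\nu$ measure whose lines have the three properties and satisfy:

**(G1)** $p$ is the only point of $S_0\cap B(p,r_0)$ on the line $p\bar y$.

**(G2)** $\mu(T(p,y,t))\le Mt^m$ for all $t>0$.

From now on, constants depend only on $d$, $M$ and the similarity. Choose an admissible $a$ close to $1$ and a small $\eta>0$, depending only on these data. Pass to a compact subset $G$ of positive measure on which, for some $l_0$:

**(G3)** the direction of $p\bar y$ gives an $l$-good pair for all $l\ge l_0$.

Write $G_p=\{y:(p,y)\in G\}$. For a dyadic cube $W$, put $S_W=\{p:G_p\cap W\neq\emptyset\}$. All indices $k,l$ below are large.

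### Step 2: a tube estimate

**Claim.** *Let $W$ have side $\rho=\rho_l$, and let $\Lambda$ be a line passing within $O(\rho)$ of $\bar y$ for some $y\in W$. Let $0<r\le1$ and $\rho^2\le t\le\rho$. Let $\Gamma\subset S_W$ have diameter $O(r)$ and lie within $O(tr)$ of $\Lambda$. Then*
$$
\Gamma\text{ is covered by }O(1)\text{ balls of radius }\rho r,\quad\text{and}\quad\mu(\Gamma)=O((tr)^m).\tag{6}
$$

For $q\in\Gamma$ pick $z\in G_q\cap W$. The line $q\bar z$ makes an angle $O(\rho)$ with $\Lambda$. So the $\rho r$-neighbourhood of $\Gamma$ lies in $T(q,z,C\rho r)$. By (5) and (G2), a maximal $\rho r$-separated subset of $\Gamma$ has $O(1)$ points.

Moreover, $\Gamma\cap B(q,\rho r)\subset T(q,z,C(t+\rho^2)r)$. By (G2), this set has measure $O((tr)^m)$. This proves the claim.

### Step 3: a cube of nearly uniformly distributed slopes

By Lusin's theorem there is a compact set $S_1\subset\{p:\nu(G_p)>0\}$ of positive measure on which $p\mapsto1_{G_p}\in L^1(\nu)$ is continuous. By (5) and the density theorem, there are $t_0>0$ and a compact $S_2\subset S_1$ of positive measure with
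$$\mu(S_1\cap B(p,t))\ge t^m/(2M)\qquad(p\in S_2,\ t\le t_0).$$

Let $\sigma_x$ be the image of $\nu|_{G_x}$ under $y\mapsto\pi(x,\bar y)$. Put $\mathcal Q_n(x)=2^{nm}\sum_I\sigma_x(I)^2$, where $I$ runs over the dyadic cubes of side $2^{-n}$ in $\mathbb R^m$.

Fix $y,z\in F_0$. Consider the points $x$ with $(x,y)\in G$ and $|\pi(x,\bar y)-\pi(x,\bar z)|\le\sqrt m\,2^{-n}$. For each of them, the line $x\bar y$ makes an angle at most $C2^{-n}/|\bar y-\bar z|$ with the line $\bar y\bar z$. So they all lie in $T(x_0,y,C2^{-n}/|\bar y-\bar z|)$, where $x_0$ is any one of them. By (G2),
$$\int\mathcal Q_n\,d\mu\le C\iint\min(2^{nm},|\bar y-\bar z|^{-m})\,d\nu\,d\nu.$$
By (a), $\mathcal Q_n(x)=O_x(n^3)$ for almost every $x$. Fix such an $x\in S_2$ at which Fact 3 holds for $S_2$. Write $\sigma=\sigma_x$, and let $\tilde\sigma$ be its normalization.

By Jensen's inequality, for large $n$,
$$H_n:=\sum_I\tilde\sigma(I)\log\big(2^{nm}\tilde\sigma(I)\big)\le4\log n.$$
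Thus $H_{n_k}\le4k\log a$ for large $k$. Consequently $H_{n_{k+1}}-H_{n_{k-1}}\le9\log a$ for infinitely many $k$. Fix a very large such $k$, and put $s=\rho_{k-1}$.

This difference is the $\tilde\sigma$-average, over cubes $I$ of side $s$, of the relative entropy of $(\sigma(J)/\sigma(I))_J$ with respect to the uniform distribution. Here $J$ runs over the dyadic subcubes of $I$ of side $\rho_{k+1}$. So the cubes $I$ whose relative entropy is at most $18\log a$ carry at least half of $\sigma$.

Call $J$ *light* if $\sigma(J)<\frac12\sigma(I)|J|/|I|$. For each of these cubes $I$, Pinsker's inequality gives
$$
\sum_{J\text{ light}}|J|\le12\sqrt{\log a}\ |I|.\tag{7}
$$

Let $N_k$ be the union of the cubes of side $\rho_k$ meeting $G_x$. Since $G_x$ is compact, $\nu(N_k\setminus G_x)\to0$. As $k$ is large, we can choose $I$ with $\sigma(I)>0$ that satisfies (7) and
$$\nu\{y\in N_k\setminus G_x:\ \pi(x,\bar y)\in I\}\le\eta\,\sigma(I).$$

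Let $Y$ be the union of the cubes $W$ of side $\rho_k$ such that $\nu(W\cap G_x)>0$ and $\pi(x,\bar y)\in I$ for all $y\in W$. Then
$$\nu(Y\setminus G_x)\le\eta\,\sigma(I),\qquad\nu(Y)\le2\sigma(I).$$
Since $\rho_k/s$ is small, $Y$ contains almost every $y\in G_x$ with $\pi(x,\bar y)\in\frac34I$. By (7), $Y$ is nonempty.

### Step 4: many approximately collinear triples

By Fact 3 there is $x_1\in S_2$ with $\pi(x,x_1)$ within $s/100$ of the centre of $I$, and with $r=|x-x_1|$ as small as we like. Put
$$A_0=S_1\cap B(x,sr/100),\qquad A_1=S_1\cap B(x_1,sr/100),\qquad A=A_0\cup A_1.$$
Take $r$ much smaller than $r_0$, $t_0$ and $\rho_{k+1}$. Then $\mu(A_i)\approx(sr)^m$, and $\pi(p,q)\in\frac12I$ on $A_0\times A_1$. By the continuity of $p\mapsto1_{G_p}$, we may also arrange that, for all $p\in A$,
$$
\nu(Y\setminus G_p)\le2\eta\,\sigma(I),\quad\text{and $G_p$ meets every cube of side $\rho_k$ in $Y$.}\tag{8}
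$$

Define the antisymmetric bilinear map $u\wedge v=v_*u'-u_*v'\in\mathbb R^m$, and set
$$
D(p,q,y)=(q-p)\wedge(\bar y-p)=(q_*-p_*)(\bar y_*-p_*)\big(\pi(p,q)-\pi(p,\bar y)\big).
$$
On $A_0\times A_1\times Y$, the number $|D|$ is comparable to the distance from $q$ to the line $p\bar y$. It is also comparable to the distance from $p$ to the line $q\bar y$.

Fix $0\le\phi\in C_c^\infty(\mathbb R^m)$ with $\phi\ge1$ on $B(0,2\sqrt m)$, and let $\phi_t=t^{-m}\phi(\cdot/t)$. Let $w_l(p,y)$ be the indicator of the condition $p\in S_{W_l(y)}$, so that $w_l\ge w_{l+1}\ge1_G$. Define
$$
\mathcal T(l,\varepsilon)=\int_Y\int_{A_0}\int_{A_1}w_l(p,y)\,w_l(q,y)\,\phi_{\varepsilon r}(D(p,q,y))\,d\mu(q)\,d\mu(p)\,d\nu(y),
$$
and put $\Theta=\sigma(I)(sr)^m$. We claim that
$$
\mathcal T(k,\rho_{k+1})\ge c_0\Theta.\tag{9}
$$

Write $\varepsilon=\rho_{k+1}$. Fix $p\in A_0$ and a subcube $J$ of $I$ of side $\varepsilon$. If $\{q\in A_1:\pi(p,q)\in J\}$ contains a point $q$, choose $y\in G_q\cap Y$ by (8). The lines $pq$ and $q\bar y$ make an angle $O(s)$. So the whole set lies in $T(q,y,C(\varepsilon+s^2)r)$. By (4) and (G2), it has measure $O((\varepsilon r)^m)$.

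By (7), the points $q$ for which $\pi(p,q)$ lies in a light cube therefore have measure at most $C\sqrt{\log a}\,(sr)^m$. By the choice of $a$, this is at most $\mu(A_1)/2$.

For any other $q$, let $J$ be the cube containing $\pi(p,q)$. Almost every $y\in G_x$ with $\pi(x,\bar y)\in J$ lies in $Y$ and satisfies $|D|\le2\sqrt m\,\varepsilon r$. Both weights equal $1$, by (8). Hence
$$\mathcal T(k,\varepsilon)\ge(\varepsilon r)^{-m}\cdot\tfrac12\mu(A_0)\mu(A_1)\cdot\tfrac12\sigma(I)(\varepsilon/s)^m,$$
which is (9).

### Step 5: refining the weights

Apply (6) with $t=\rho_{l+2}$. For all $(p,y)\in A_0\times Y$,
$$\int_{A_1}w_l(q,y)\,\phi_{\rho_{l+2}r}(D)\,d\mu(q)\le C.$$
The same bound holds with the roles of $p$ and $q$ exchanged. Therefore
$$0\le\mathcal T(l,\rho_{l+2})-\mathcal T(l+1,\rho_{l+2})\le C\int_{A\times Y}(w_l-w_{l+1})\,d\mu\,d\nu.$$
The right side telescopes. Using $w_l\ge1_G$ and (8), we obtain
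$$
\sum_{l\ge k}\big|\mathcal T(l,\rho_{l+2})-\mathcal T(l+1,\rho_{l+2})\big|\le C\eta\,\Theta.\tag{10}
$$

### Step 6: refining the accuracy

We prove that, for $l\ge k$,
$$
\big|\mathcal T(l,\rho_{l+2})-\mathcal T(l,\rho_{l+1})\big|\le Cl^{-2}\Theta.\tag{11}
$$
Write $\rho=\rho_l$, $\varepsilon=\rho_{l+1}$, $\varepsilon'=\rho_{l+2}$ and $\psi=\phi_{\varepsilon'r}-\phi_{\varepsilon r}$.

Fix a cube $W\subset Y$ of side $\rho$. Partition $A_i\cap S_W$ into cells $U_i$ by a grid of side $\rho r$. By (G2), $\mu(U_i)\le C(\rho r)^m$. Call $(U_0,U_1)$ *active* if $\psi(D)$ is nonzero at some point $(p_0,q_0,y_0)\in U_0\times U_1\times W$.

The cells that are active with a given cell lie within $O(\rho r)$ of one line joining that cell to a point $\bar y$, $y\in W$. By (6), there are $O(1)$ of them. So it suffices to show, for each active pair, that
$$
\Big|\int_{U_0\times U_1\times W}\psi(D)\Big|\le Cl^{-2}\big(\mu(U_0)+\mu(U_1)\big)\nu(W).\tag{12}
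$$
Summing (12) gives the bound $Cl^{-2}\mu(A)\nu(Y)$, and hence (11).

*Linearization.* On $U_0\times U_1\times W$ we have $D=\widetilde D+O(\rho^2r)$, where
$$
\widetilde D=D(p_0,q_0,y_0)+(p-p_0)\wedge(q_0-\bar y_0)+(q-q_0)\wedge(\bar y_0-p_0)+(q_0-p_0)\wedge(\bar y-\bar y_0).
$$
By (4), replacing $D$ by $\widetilde D$ in (12) costs at most
$$C(\varepsilon'r)^{-m-1}\rho^2r\,(\rho r)^m\mu(U_0)\nu(W)\le C\rho^{1/2}\mu(U_0)\nu(W),$$
which is acceptable.

Let $\beta_0,\beta_1,\beta_2$ be the images of $\mu|_{U_0},\mu|_{U_1},\nu|_W$ under the three nonconstant terms of $\widetilde D$. By Fourier inversion,
$$
\Big|\int\psi(\widetilde D)\Big|\le\int_{\mathbb R^m}|\widehat\psi|\,|\widehat{\beta_0}|\,|\widehat{\beta_1}|\,|\widehat{\beta_2}|\,d\omega.\tag{13}
$$
Put $\chi(\omega)=(1+\varepsilon'r|\omega|)^{-m-1}$.

*The factors $\beta_0$ and $\beta_1$.* The fibres of the map defining $\beta_0$ are lines parallel to $q_0\bar y_0$. Since $|D(p_0,q_0,y_0)|\le C\varepsilon r$, every fibre that meets $U_0$ passes within $O(\rho r)$ of $\bar y_0$. The same holds for $\beta_1$ and $U_1$. So (6) gives $\beta_i(B(z,\varepsilon'r))\le C(\varepsilon'r)^m$ for all $z$.

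Let $\varphi$ be the normalized indicator of $B(0,\varepsilon'r)$. Then $\|\beta_i*\varphi\|_2^2\le C\mu(U_i)$, and this bound persists when $\beta_i$ is multiplied by a character. By Plancherel's theorem, $|\widehat{\beta_i}|^2$ has integral $O(\mu(U_i))$ over every ball of radius $1/(\varepsilon'r)$. Thus
$$
\int\chi\,|\widehat{\beta_i}|^2\le C\mu(U_i)\qquad(i=0,1).\tag{14}
$$

*The factor $\beta_2$.* We have $\omega\cdot((q_0-p_0)\wedge v)=\zeta\cdot v$ for all $v$, where $\zeta\perp q_0-p_0$ and $|\zeta|\approx r|\omega|$. Choose $y_1\in G_{p_0}\cap W$. The lines $p_0q_0$ and $p_0\bar y_1$ make an angle $O(\rho)$. So $\zeta$ is within $C\rho|\zeta|$ of a vector orthogonal to the line $p_0\bar y_1$.

The function $|\widehat{\nu|_W}|$ is $C\rho\,\nu(W)$-Lipschitz. Hence (G3) and (4) give
$$
|\widehat{\beta_2}(\omega)|\le\Big(l^{-2}+\frac{Cl^2\rho^2}{\varepsilon'}\Big)\nu(W)\le2l^{-2}\nu(W)\qquad\text{when }\ \frac{l^{-2}}{\varepsilon}\le r|\omega|\le\frac{l^2}{\varepsilon'}.
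$$
We have $|\widehat\psi|\le C\chi$ everywhere. Outside the displayed range we have $|\widehat\psi|\le Cl^{-2}\chi$, because $|\widehat\psi(\omega)|\le C\varepsilon r|\omega|$ and $\widehat\phi$ decays rapidly. So for every $\omega$,
$$|\widehat\psi|\,|\widehat{\beta_2}|\le Cl^{-2}\nu(W)\chi.$$
Now (13), (14) and Cauchy–Schwarz prove (12).

### Step 7: conclusion

By (9), (10) and (11), for every $l\ge k$,
$$\mathcal T(l,\rho_{l+1})\ge(c_0-C\eta-C/k)\,\Theta>0.$$
So there are $p_l\in A_0$, $q_l\in A_1$ and $y_l\in Y$ such that $W_l(y_l)$ meets $G_{p_l}$ and $|D(p_l,q_l,y_l)|\le C\rho_{l+1}r$.

The sets $G$, $A_0$ and $A_1$ are compact. A subsequence therefore converges to a triple with $(p,y)\in G$, $p\in A_0$, $q\in A_1$ and $D(p,q,y)=0$. Then $q\in S_0$ lies on the line $p\bar y$, and $0<|q-p|<r_0$. This contradicts (G1). ∎

## 5. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* By Fact 1 we may discard a null subset of $E$ and assume that $E$ is $\sigma$-compact. The set of pairs $(y,L)$ for which $y+L$ meets $E\setminus\{y\}$ is then $\sigma$-compact, so Fubini's theorem applies to it. It suffices to prove invisibility from $\nu$-almost every point, for each measure $\nu$ given by Lemma 3.

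Let $P$ be a Haar-random orthogonal map of $\mathbb R^d$ followed by the coordinate projection onto $\mathbb R^{m+1}$. Let $\theta$ be an independent uniformly random line through $0$ in $\mathbb R^{m+1}$. Then $P^{-1}\theta$ is a uniformly random $(d-m)$-plane. We check that Proposition 4 applies to $S=P(E)$ for almost every $P$.

- By Fact 4 and Fubini's theorem, $S$ has null projection onto almost every hyperplane. So $S$ is purely unrectifiable.
- Let $\bar\mu$ be the image of $\mathcal H^m|_E$ under $P$. It has positive lower $m$-density $\bar\mu$-almost everywhere, and $\mathcal H^m|_S\le\bar\mu$. The ratio $\mathcal H^m(S\cap B(p,t))/\bar\mu(B(p,t))$ has a positive limit at almost every $p\in S$. So $S$ has positive lower density.
- By Fact 1, $\mathbb E|Pz|^{-m}\le C|z|^{-m}$. By the growth bound on $\nu$, the double integral in (a) has expectation $O(n)$. So (a) holds almost surely.
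- Condition (b) follows from Lemma 3 and Fubini's theorem.

Thus, for $\nu$-almost every $y$ and almost every $(P,\theta)$,
$$E\cap(y+P^{-1}\theta)\subset y+\ker P.$$
Since $\mathcal H^{m+1}(E)=0$, Fact 1 shows that $y+\ker P$ almost surely misses $E\setminus\{y\}$. Hence $E$ is invisible from $y$. ∎

*Proof of Corollary B.* At almost every point of a rectifiable subset of $E$ we have $\alpha_E(y,r)\to0$. So (H) forces $E$ to be purely unrectifiable, and Theorem A applies with $F=E$. By Fubini's theorem, $E_V$ has full measure for almost every $V$.

Suppose $E$ is compact, $x\in E_V$, $x_i\in E$ and $P_Vx_i\to P_Vx$. Every limit point of $(x_i)$ lies in $E\cap(x+V^\perp)=\{x\}$. So $x_i\to x$, and the inverse is continuous. ∎
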